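\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{const}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ztwo}{{\mathbb{Z}/2}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\der}{\mathbf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
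\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Kth}{\mathrm{K}}
\newcommand{\Lth}{\mathrm{L}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Witt}{\mathrm{W}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\THR}{\mathrm{THR}}
\newcommand{\TCR}{\mathrm{TCR}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\met}{\mathrm{met}}
\newcommand{\Pn}{\mathrm{Pn}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\UNil}{\mathrm{UNil}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\qu}{\mathrm{quad}}
\newcommand{\colim}{\mathop{\mathrm{colim}}}
\DeclareMathOperator{\Spec}{Spec}

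\begin{document}

\title[Homotopy invariance of hermitian $K$-theory]{Real topological cyclic homology and homotopy invariance of hermitian $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hermitian $K$-groups of symmetric bilinear, alternating, and quadratic forms over a finite dimensional regular noetherian ring are homotopy invariant,
with the single exception of the Grothendieck-Witt group of quadratic forms in characteristic $2$.
Ramified rings of mixed characteristic are allowed.
We also compare these groups with homotopy symmetric Grothendieck-Witt groups in a range independent of the dimension,
deduce localization sequences,
and describe Cappell's $\UNil$ groups of regular rings.
The tool is a formula for the effect of a change of Poincar\'e structure on $L$-theory.
A special case identifies the geometric fixed points of real topological cyclic homology with normal $L$-theory,
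as conjectured by Nikolaus and announced by Harpaz, Nikolaus, and Shah.
\end{abstract}
\maketitle

\section{Introduction}

Real topological Hochschild homology $\THR$ and real topological cyclic homology $\TCR$ are meant to approximate hermitian $K$-theory,
see \cite{DMPR} and \cite{DMP}.
Park \cite{Park} extended them to log schemes and represented them in logarithmic motivic homotopy theory,
and he later related $\TCR$ to syntomic cohomology \cite{Park2}.
The geometric fixed points of $\THR$ of a ring vanish when $2$ is invertible,
so these theories are aimed at questions about forms at the prime $2$.
In this article,
we settle one such question.

\medskip

Log schemes enter \cite{Park} because $\THH$ and $\THR$ lack two properties that Quillen \cite{Qui} proved for the algebraic $K$-theory of regular schemes:
$\A^1$-invariance and the localization sequence.
The question is whether hermitian $K$-theory has them.
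For a commutative ring $R$ and $\lambda\in\{\sym,\alt,\qu\}$,
consider the groupoid of finitely generated projective $R$-modules with a nonsingular symmetric bilinear, alternating, or quadratic form.
For $n\geq 0$,
let $\GW_n^\lambda(R)$ be the $n$th homotopy group of its group completion.
Thus $\GW^\alt$ is symplectic $K$-theory, and $\GW^\qu$ is orthogonal $K$-theory.
If $R$ is regular and $2$ is invertible,
then the homotopy invariance of these groups goes back to Karoubi \cite{Kar}.

\medskip

Without $1/2$,
the following was known.
Calm\`es, Harpaz, and Nardin \cite{CHN} proved $\A^1$-invariance and d\'evissage for the variant $\GW^s$ built from homotopy symmetric forms on complexes.
They also observed that the nonconnective spectra $\GW^\lambda$ are not $\A^1$-invariant.
By \cite{CDH3},
the map $\GW_n^\sym(R)\to \GW_n^s(R)$ is bijective for $n\geq \dim R-1$ if $R$ is regular.
Schlichting \cite{Sch} showed that it is bijective for $n\geq -1$ and injective for $n=-2$ if $R$ moreover contains a field or is smooth over a Dedekind domain.
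He deduced that the groups $\GW_n^\sym$ and $\GW_n^\alt$ of such rings are homotopy invariant for $n\geq 0$.
Our main result covers ramified regular rings too,
and it includes quadratic forms in all degrees.

\begin{thm}[Theorem \ref{inv.1}]
\label{intro.1}
Let $R$ be a finite dimensional regular noetherian domain.
For $\lambda\in \{\sym,\alt,\qu\}$ and $n\geq 0$,
the map
\[
\GW_n^\lambda(R)\to \GW_n^\lambda(R[t])
\]
is an isomorphism,
with exactly one exception:
$\lambda=\qu$, $n=0$, and $R$ has characteristic $2$.
\end{thm}

In particular,
the homology of the stable symplectic and split orthogonal groups is homotopy invariant over every such ring.
In degree $0$,
we obtain the stable form of the Bass-Quillen problem for these groups, see Corollary \ref{inv.2}.
We refer to \cite{Ces} for this problem.
The ramified case is not a formality,
since other properties of $K$-theory such as Gersten injectivity with finite coefficients fail there \cite{Feld}.

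For Witt groups,
Karoubi's theorem holds over every $\Z[1/2]$-algebra.
We say that a noetherian ring is \emph{regular at $2$} if its localization at every prime ideal containing $2$ is regular.

\begin{thm}[Theorem \ref{inv.3}]
\label{intro.2}
Let $R$ be a finite dimensional noetherian ring that is regular at $2$.
Then the map $\Witt(R)\to \Witt(R[t])$ of Witt rings of symmetric bilinear forms is an isomorphism.
If $R$ is $2$-torsion free,
then the same holds for the Witt groups of quadratic forms.
\end{thm}

We also describe Cappell's groups $\UNil_n(R;R,R)$ for all $n$ and all finite dimensional regular noetherian rings $R$ in Theorem \ref{inv.5}.
The case $R=\Z$ is the subject of \cite{CR}, \cite{CD}, and \cite{BR}.
These results rest on the following comparison,
which also yields a localization sequence (Theorem \ref{inv.6}).
Here, $\epsilon:=-$ for $\lambda=\alt$, and $\epsilon:=+$ otherwise.

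\begin{thm}[Theorem \ref{reg.6}]
\label{intro.3}
Let $R$ be a noetherian ring that is regular at $2$,
and define $c_\lambda$ by the table
\begin{equation}
\label{intro.3.1}
\begin{array}{l|ccc}
& c_\sym & c_\alt & c_\qu
\\
\hline
\text{$R$ is $2$-torsion free} & -3 & -1 & 1
\\
\text{$R$ is an $\F_2$-algebra} & -2 & 0 & 2
\end{array}
\end{equation}
Then $\GW_n^\lambda(R)\to \pi_n\GW_\epsilon^s(R)$ is bijective for $n>c_\lambda$ and injective for $n=c_\lambda$.
\end{thm}

\medskip

Our method comes from $\TCR$.
For a bounded below ring spectrum $A$ with anti-involution,
Dotto, Moi, and Patchkoria \cite[Theorem A]{DMP} expressed $\Phi^\Ztwo \TCR(A;2)$ as the equalizer of two maps to the tensor square of $\Phi^\Ztwo A$.
In Theorem \ref{wu.5},
we show that an equalizer of the same shape computes the cofiber of $\Lth(\cC,\cQ')\to \Lth(\cC,\cQ)$ for any map $\cQ'\to \cQ$ of Poincar\'e structures with the same duality.
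If $\cQ'$ is the quadratic structure,
then we obtain the following.

\begin{thm}[Theorem \ref{tcr.1}]
\label{intro.4}
For a bounded below ring spectrum $A$ with anti-involution,
there is a natural fiber sequence
\[
\Lth^q(A)\to \Lth(A)\to \Phi^\Ztwo \TCR(A;2).
\]
\end{thm}

The statement of Theorem \ref{intro.4} is not ours.
It was conjectured by Nikolaus, and a proof was announced by Harpaz, Nikolaus, and Shah,
see the introduction of \cite{DMP}.
As far as we know, that proof has not been published.
The idea behind Theorem \ref{wu.5} is Weiss's computation of the cobordism groups of algebraic normal complexes by chain bundles \cite{Wei},
which Connolly and Ranicki \cite{CR} applied to $\UNil$ of Dedekind domains.
We need a relative version,
so we give a complete proof.
We do not construct the real cyclotomic trace as a map of $\Ztwo$-spectra,
which is also part of the announced work.

The relative version lets us treat the Postnikov layers of $R^{t\Ztwo}$ one at a time.
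Each nonzero layer is a shift of the module $R/2$ on which $R$ acts through the Frobenius.
If $R$ is regular,
then this module has flat dimension at most $1$, however singular $R/2$ is.
This is why $\dim R$ does not appear in Theorem \ref{intro.3}.
Over $R[t]$,
one of the two maps in the equalizer preserves the degree in $t$, and the other halves it.
This gains the one extra degree that is needed for quadratic forms.

\subsection*{Organization of the article}

The proof of Theorem \ref{intro.1} has the following ingredients:
\begin{itemize}
\item[(1)] $\A^1$-invariance of $\GW^s$.
\item[(2)] The equalizer formula for a change of Poincar\'e structure.
\item[(3)] The analysis of this equalizer for regular rings and their polynomial rings.
\end{itemize}
We take (1) from \cite{CHN}.
In \S\ref{poin},
we list the facts on Poincar\'e $\infty$-categories that we use.
We prove (2) in \S\ref{wu} and relate it to $\TCR$ in \S\ref{tcr}.
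In \S\ref{reg},
we carry out (3).
In \S\ref{inv},
we combine the three ingredients and discuss consequences.

\section{Poincar\'e $\infty$-categories}
\label{poin}

We follow \cite{CDH1} and \cite{CDH2}.
A Poincar\'e $\infty$-category is a small stable $\infty$-category $\cC$ with a quadratic (i.e., reduced and $2$-excisive) functor $\cQ\colon \cC^{op}\to \Sp$ whose cross effect has the form $B(x,y)\simeq \hom(x,Dy)$ for a perfect duality $D$.
Let
\[
f\colon \cQ(x)\to B(x,x)
\]
be the canonical map.
Let $\Pn(\cC,\cQ)$ be the space of pairs $(x,q)$ with $q\in \Omega^\infty\cQ(x)$ such that $f(q)\colon x\to Dx$ is an equivalence.
We set $\cQ^{[n]}:=\Sigma^n\cQ$.

The metabolic category $\Met(\cC,\cQ)$ is the category of arrows $y\to x$ in $\cC$ with the Poincar\'e structure $\fib(\cQ(x)\to \cQ(y))$.
We have the \emph{metabolic sequence}
\begin{equation}
\label{poin.0.1}
(\cC,\cQ^{[-1]})\to \Met(\cC,\cQ)\xrightarrow{\met} (\cC,\cQ)
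\end{equation}
given by $y\mapsto (y\to 0)$ and $(y\to x)\mapsto x$.
A Poincar\'e object is \emph{metabolic} if it lifts along $\met$.
The group $\Lth_0(\cC,\cQ)$ is the quotient of the monoid $\pi_0\Pn(\cC,\cQ)$ by the metabolic objects,
and $\Lth_n(\cC,\cQ):=\Lth_0(\cC,\cQ^{[-n]})$.
We will use the following facts.

\begin{itemize}
\item[(P1)] \cite[\S\S 1.1, 2.4]{CDH1}.
For a fiber sequence $u\to a\to b$ in $\cC$,
there is an equivalence
\[
\cofib(\cQ(b)\to \cQ(a))\simeq \cQ(u)\times_{B(u,u)}B(a,u).
\]
It exists for every quadratic functor $\cQ$ and is natural in $\cQ$.
A point of the left-h side is a form on the object $a\to b$ of $\Met(\cC,\cQ^{[1]})$.
This form is Poincar\'e if and only if its component in $B(a,u)$ is an equivalence $a\to Du$.
This is Ranicki's algebraic Thom construction.

\item[(P2)] \cite[\S\S 3.6, 4.4]{CDH2}.
Let $\rho_n(\cC,\cQ)$ be the category of diagrams in $\cC$ indexed by the faces of the $n$-simplex,
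with the Poincar\'e structure given by the limit of $\cQ$.
The $L$-space is $\cL(\cC,\cQ):=|\Pn(\rho_\bullet(\cC,\cQ))|$,
and $\pi_0\cL=\Lth_0$.
The functor $\cL$ sends \eqref{poin.0.1} to a fiber sequence with contractible middle term.
Hence the spaces $\cL(\cC,\cQ^{[n]})$ form a spectrum $\Lth(\cC,\cQ)$.
The simplicial spectrum $\Lth(\rho_\bullet(\cC,\cQ))$ is essentially constant.

\item[(P3)] \cite[\S\S 1.2, 4.4]{CDH2}.
The functor $\Lth$ preserves filtered colimits and pullbacks along $\met$.

\item[(P4)] \cite[\S 4.4]{CDH2}.
There is a natural fiber sequence $\Kth(\cC)_{h\Ztwo}\to \GW(\cC,\cQ)\to \Lth(\cC,\cQ)$,
whose first term depends only on the duality.
\end{itemize}

\section{Change of Poincar\'e structures}
\label{wu}

A map of Poincar\'e structures with the same duality has an exact functor as its cofiber.
It is convenient to record the map to this cofiber.

\begin{df}
\label{wu.1}
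A \emph{Wu datum} $\cW=(\cC,\cQ,v)$ is a Poincar\'e $\infty$-category $(\cC,\cQ)$ with a natural transformation $v\colon \cQ\to \cE$ to an exact functor $\cE\colon \cC^{op}\to \Sp$.
Then $\cQ_v:=\fib(v)$ is a Poincar\'e structure with the same duality.
A morphism of Wu data is a Poincar\'e functor together with a compatible transformation of the exact functors.

We define Wu data $\cW^{[n]}$, $\Met(\cW)$, and $\rho_n\cW$ by applying to $\cE$ the same formulas as to $\cQ$.
\end{df}

\begin{const}
\label{wu.2}
Let $\cW$ be a Wu datum,
and let $C\in \Ind(\cC)$ be the object representing $\cE$.
A \emph{bundle on $x\in \cC$} is a natural transformation $w\colon B(-,x)\to \cE$.
By the Yoneda lemma,
this is the same as a point of $\Omega^\infty\cE(Dx)$, or a map $Dx\to C$.
We form the equalizer
\[
T(x,w):=\eq\big(v,\,w\circ f\colon \cQ(x)\rightrightarrows \cE(x)\big).
\]
For a map $g\colon y\to x$ and a bundle $w$ on $y$,
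let $g_*w$ be the composite $B(-,x)\to B(-,y)\to \cE$.
Restriction along $g$ gives a map $T(x,g_*w)\to T(y,w)$.
In this way, $(Dx\to C)\mapsto T(x,w)$ is a functor on the filtered $\infty$-category $\cC_{/C}$.
We set
\[
T(\cW):=\colim_{\cC_{/C}} T(x,w).
\]
This is functorial in $\cW$.
Shifting $B$ and $\cE$ simultaneously does not change the bundles,
so $T(\cW^{[n]})\simeq \Sigma^n T(\cW)$.

For a closed formula,
extend the functors
\[
F(V):=\cQ(DV),
\quad
V\boxtimes V':=\hom(DV,V')
\]
from $\cC$ to $\Ind(\cC)$ by filtered colimits.
We have the map $f\colon F(V)\to V\boxtimes V$,
and $v$ becomes a map $r\colon F(V)\to V\boxtimes C$.
For $w\colon V\to C$,
the spectrum $T(DV,w)$ is the equalizer of $r$ and $(\id\boxtimes w)\circ f$.
Passing to the colimit, we get
\begin{equation}
\label{wu.2.1}
T(\cW)\simeq \eq\big(r,f\colon F(C)\rightrightarrows C\boxtimes C\big).
\end{equation}

A \emph{normal object} is a triple $(x,w,z)$, where $w$ is a bundle on $x$ and $z\in \Omega^\infty T(x,w)$.
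Let $\cN(\cW)$ be the space of normal objects.
Taking the image of $z$ in the colimit defines a natural map
\[
\mathrm{cl}\colon \cN(\cW)\to \Omega^\infty T(\cW).
\]
\end{const}

Consider the pullback of Poincar\'e $\infty$-categories
\[
\cM(\cW):=\Met(\cC,\cQ^{[1]})\times_{(\cC,\cQ^{[1]})}(\cC,\cQ_v^{[1]}).
\]
It is the category of arrows $a\to b$ with the Poincar\'e structure $\cofib(\cQ_v(b)\to \cQ(a))$,
and it has the same duality as $\Met(\cC,\cQ^{[1]})$.
By (P2) and (P3),
we have
\begin{equation}
\label{wu.2.2}
\Lth(\cM(\cW))\simeq \cofib(\Lth(\cC,\cQ_v)\to \Lth(\cC,\cQ)).
\end{equation}
Since finite limits of spectra commute with each other,
$\cM$ commutes with shifts, $\Met$, and $\rho_n$.

\begin{lem}
\label{wu.3}
There is a natural equivalence $\Pn(\cM(\cW))\simeq \cN(\cW)$.
\end{lem}
\begin{proof}
Let $u\xrightarrow{j} a\to b$ be a fiber sequence.
The transformation $v$ induces a commutative square
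\[
\begin{tikzcd}
\cofib(\cQ_v(b)\to \cQ(a))\ar[r]\ar[d]&
\cofib(\cQ(b)\to \cQ(a))\ar[d]
\\
\cE(a)\ar[r]&
\cofib(\cE(b)\to \cE(a))\simeq \cE(u).
\end{tikzcd}
\]
The induced map on horizontal fibers is the identity of $\cE(b)$,
so the square is cartesian.
By the naturality in (P1) applied to $v\colon \cQ\to \cE$,
the right vertical map is the projection to $\cQ(u)$ followed by $v$.
Hence the Poincar\'e structure of $\cM(\cW)$ has the value
\[
\cE(a)\times_{\cE(u)}\cQ(u)\times_{B(u,u)}B(a,u).
\]
By (P1),
a Poincar\'e object therefore consists of a map $j\colon u\to a$,
points $w\in \Omega^\infty\cE(a)$ and $q\in \Omega^\infty\cQ(u)$,
an equivalence $p\colon a\to Du$,
and paths $pj\simeq f(q)$ and $j^*w\simeq v(q)$.

Given $(u,q)$,
the space of choices of $a$, $p$, $j$, and the first path is contractible,
with canonical point $a=Du$, $p=\id$, $j=f(q)$.
What remains is an object $u$, a bundle $w$ on $u$, a form $q$, and a path $w(f(q))\simeq v(q)$.
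This is a normal object.
\end{proof}

\begin{lem}
\label{wu.4}
Let $\xi=(g\colon y\to x)$ be an object of $\Met(\cW)$.
\begin{enumerate}
\item[\textup{(1)}]
There is a natural equivalence $w\mapsto \tilde{w}$ from bundles on $y$ to bundles on $\xi$.
The functor $\met$ sends $\tilde{w}$ to $g_*w$.
\item[\textup{(2)}]
We have $T(\xi,\tilde{w})\simeq \fib(T(x,g_*w)\to T(y,w))$,
and $\met$ induces the projection to $T(x,g_*w)$.
\item[\textup{(3)}]
$T(\cW^{[-1]})\to T(\Met(\cW))\to T(\cW)$ is a fiber sequence with zero middle term.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $\xi'=(y'\to x')$,
the cross effect and the exact functor of $\Met(\cW)$ are
\[
B_{\met}(\xi',\xi)=\fib(B(x',x)\to B(y',y)),
\quad
\cE_{\met}(\xi')=\fib(\cE(x')\to \cE(y')).
\]
Let $\tilde{w}$ be the map on fibers induced by $g_*w\colon B(x',x)\to \cE(x')$ and $w\colon B(y',y)\to \cE(y')$.

For any arrow $\zeta$ with cofiber $c$,
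we have $\cE_{\met}(\zeta)\simeq \cE(c)$ and $\hom((y'\to 0),\zeta)\simeq \hom(\Sigma y',c)$.
By the Yoneda lemma,
restriction to the objects $y'\to 0$ is thus an equivalence from transformations $\hom(-,\zeta)\to \cE_{\met}$ to transformations $\hom(\Sigma-,c)\to \cE(\Sigma -)$.
Apply this to the dual $\zeta$ of $\xi$.
The restriction of $\tilde{w}$ is $\Sigma^{-1}w$,
so $w\mapsto \tilde{w}$ is an equivalence.
The image of $\tilde{w}$ under $\met$ is its restriction to the objects $0\to x'$,
which is $g_*w$.

(2) On $\xi$,
each of the maps $v$, $f$, and $\tilde{w}$ is the fiber of the corresponding maps on $x$ and $y$.

(3) Take the colimit of (2) over all pairs $(\xi,w)$.
The pairs with $g=\id$ form a copy of $\cC_{/C}$.
The map $(y=y)\to (y\to x)$ exhibits this copy as a reflective subcategory, so it is cofinal.
Hence $T(\Met(\cW))$ is the fiber of the identity of $T:=T(\cW)$.
The sequence in question becomes $\fib(0\to T)\to \fib(T= T)\to T$.
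\end{proof}

\begin{thm}
\label{wu.5}
For every Wu datum $\cW=(\cC,\cQ,v)$,
there is a natural fiber sequence
\[
\Lth(\cC,\cQ_v)\to \Lth(\cC,\cQ)\to T(\cW).
\]
\end{thm}
\begin{proof}
By \eqref{wu.2.2},
we need a natural equivalence $\Lth(\cM(\cW))\simeq T(\cW)$.
Consider
\[
\pi_0\mathrm{cl}\colon \pi_0\Pn(\cM(\cW))\cong \pi_0\cN(\cW)\to \pi_0 T(\cW).
\]
The orthogonal sum of $(x,w,z)$ and $(x',w',z')$ is $x\oplus x'$ with the bundle $(w,w')$ and the sum of the restrictions of $z$ and $z'$ along the two projections.
Hence $\pi_0\mathrm{cl}$ is a homomorphism.
It is surjective since the colimit defining $T(\cW)$ is filtered.

Apply Lemma \ref{wu.3} to $\Met(\cW)$.
Since $\Met(\cM(\cW))\simeq \cM(\Met(\cW))$,
a normal object is metabolic if and only if it lifts to $\cN(\Met(\cW))$.
By Lemma \ref{wu.4}(1),(2),
this means that it has the form $(x,g_*w,z)$ for some $g\colon y\to x$ and some bundle $w$ on $y$ such that $z$ maps to $0$ in $\pi_0T(y,w)$.
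As the colimit is filtered,
this holds if and only if its class in $\pi_0T(\cW)$ vanishes.
We obtain a natural isomorphism
\begin{equation}
\label{wu.5.1}
\Lth_0(\cM(\cW))\cong \pi_0T(\cW).
\end{equation}
Replacing $\cW$ with $\cW^{[-n]}$,
we get natural isomorphisms $\Lth_n(\cM(\cW))\cong \pi_nT(\cW)$ for all $n$.

In particular,
$T(\rho_\bullet\cW)$ is essentially constant by (P2).
Hence we have a natural map
\[
\alpha_{\cW}\colon
\cL(\cM(\cW))\simeq |\cN(\rho_\bullet\cW)|
\xrightarrow{\mathrm{cl}}
|\Omega^\infty T(\rho_\bullet \cW)|
\simeq \Omega^\infty T(\cW)
\]
inducing \eqref{wu.5.1} on $\pi_0$.
By (P2) and Lemma \ref{wu.4}(3),
the metabolic sequences identify the source and target of $\alpha_{\cW^{[n]}}$ with the $n$th spaces of the spectra $\Lth(\cM(\cW))$ and $T(\cW)$.
By naturality,
these maps form a map of spectra.
Its effect on $\pi_n$ is $\pi_0\alpha_{\cW^{[-n]}}$,
so it is an equivalence.
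\end{proof}

\section{Geometric fixed points of TCR}
\label{tcr}

Let $A$ be a ring spectrum with anti-involution in the sense of \cite{DMP}.
We say that $A$ is \emph{bounded below} if its underlying spectrum and its fixed points are.
The $\Ztwo$-spectrum $A$ is a module over the norm $N^\Ztwo A$ of its underlying ring spectrum,
so $C:=\Phi^\Ztwo A$ is an $A$-module.
For bounded below $A$,
the $2$-typical real topological cyclic homology satisfies
\begin{equation}
\label{tcr.0.1}
\Phi^\Ztwo\TCR(A;2)
\simeq
\eq\big(r,f\colon (A\otimes_{N^\Ztwo A}N^\Ztwo C)^\Ztwo\rightrightarrows C\otimes_A C\big)
\end{equation}
by \cite[Theorem A]{DMP}.
Here, $f$ is the map to the underlying spectrum and $r$ is the map to the geometric fixed points,
both of which are identified with $C\otimes_AC\simeq \Phi^\Ztwo\THR(A)$.

The Poincar\'e structure on $\Perf(A)$ associated with $A$ is
\[
\cQ_A(X):=\hom_{A\otimes A}(X\otimes X,A)^{h\Ztwo}\times_{\hom_A(X,A^{t\Ztwo})}\hom_A(X,C),
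\]
see \cite[\S 3.2]{CDH1}.
The fiber of the projection $v\colon \cQ_A\to \hom_A(-,C)$ is the quadratic structure.
Let $\Lth(A)$ and $\Lth^q(A)$ be the $L$-spectra of $\cQ_A$ and of this fiber.

\begin{thm}
\label{tcr.1}
If $A$ is bounded below,
then there is a natural fiber sequence
\[
\Lth^q(A)\to \Lth(A)\to \Phi^\Ztwo\TCR(A;2).
\]
\end{thm}
\begin{proof}
Apply Theorem \ref{wu.5} to $(\Perf(A),\cQ_A,v)$.
For a perfect module $V$,
the $\Ztwo$-spectrum $A\otimes_{N^\Ztwo A}N^\Ztwo V$ has underlying spectrum $V\boxtimes V$ and geometric fixed points $V\boxtimes C$,
and the pullback defining $\cQ_A(DV)$ is its Tate square.
Norms and fixed points preserve filtered colimits,
so
\[
F(V)\simeq (A\otimes_{N^\Ztwo A}N^\Ztwo V)^\Ztwo
\]
for all $A$-modules $V$,
compatibly with $f$ and $r$.
Hence \eqref{wu.2.1} is \eqref{tcr.0.1}.
The order of the two factors in the target of $r$ does not affect the equalizer,
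since $f$ is invariant under their transposition.
\end{proof}

\begin{rmk}
\label{tcr.2}
Quadratic $L$-theory of discrete rings is invariant under nilpotent extensions by a theorem of Wall, see \cite[\S 1.2]{CDH3}.
For a nilpotent ideal stable under the involution,
the relative $L$-theory therefore agrees with the relative $\Phi^\Ztwo\TCR$.
This is the geometric fixed point part of the real Dundas-Goodwillie-McCarthy theorem anticipated in \cite{Park} and \cite{Park2}.
\end{rmk}

\section{Classical forms over regular rings}
\label{reg}

From now on,
$R$ is a commutative ring with the trivial involution.
For a sign $\epsilon$,
let $\epsilon R$ be $R$ with $\Ztwo$ acting by $\epsilon$.
Let $\cQ_\epsilon^q(X)$ and $\cQ_\epsilon^s(X)$ be the homotopy orbits and the homotopy fixed points of $\hom_R(X\otimes_R X,\epsilon R)$.
Between these Poincar\'e structures on $\Perf(R)$ lie the genuine structures $\cQ_\epsilon^{\geq m}$ for $m\in \Z$ of \cite[\S 4.2]{CDH1}.
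We will use the following facts.

\begin{itemize}
\item[(R1)] By definition, there are compatible fiber sequences
\[
\cQ_\epsilon^q\to \cQ_\epsilon^{\geq m}\to \hom_R(-,\tau_{\geq m}(\epsilon R)^{t\Ztwo}),
\]
and $\cQ^s_\epsilon\simeq \colim_{m\to -\infty}\cQ_\epsilon^{\geq m}$.
An element $a\in R$ acts on $\pi_*(\epsilon R)^{t\Ztwo}$ as multiplication by $a^2$.

\item[(R2)] \cite[\S 4.2]{CDH1}, \cite[Theorem A]{HS}.
On finitely generated projective modules,
\[
\cQ^\sym:=\cQ_+^{\geq 0},
\quad
\cQ^\alt:=\cQ_-^{\geq 1},
\quad
\cQ^\qu:=\cQ_+^{\geq 2}
\]
are the groups of symmetric, alternating, and quadratic forms.
Let $\GW^\lambda(R)$ and $\Lth^\lambda(R)$ be the spectra associated with $\cQ^\lambda$.
Then $\Omega^\infty\GW^\lambda(R)$ is the group completion of the groupoid of nonsingular forms of type $\lambda$.

\item[(R3)] \cite[\S 3.5]{CDH1}.
There are equivalences $\Lth(\Perf(R),\cQ_{-\epsilon}^{\geq m+1})\simeq \Sigma^2\Lth(\Perf(R),\cQ_\epsilon^{\geq m})$,
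natural in $R$ and compatible with the change of $m$.
\end{itemize}

\begin{df}
\label{reg.1}
Let $M_R$ be the group $R/2$ with the $R$-module structure $a\cdot m:=a^2m$.
We set
\[
G_\epsilon(R):=\cofib\big(\Lth(\Perf(R),\cQ_\epsilon^{\geq 1})\to \Lth(\Perf(R),\cQ_\epsilon^{\geq 0})\big),
\quad
G:=G_+.
\]
For a functor $H$ from rings to spectra,
let $NH(R)$ be the cofiber of the split monomorphism $H(R)\to H(R[t])$.
\end{df}

For a free module $P$,
let $\Gamma^2P\subset P\otimes_R P$ be the module of symmetric tensors.
Regard it as the module of symmetric forms $b$ on $P^\vee$.
The function $x\mapsto b(x,x)\bmod 2$ is an $R$-linear map $P^\vee\to M_R$,
so we get a natural additive map $r\colon \Gamma^2P\to P\otimes_R M_R$.
In terms of a basis,
\begin{equation}
\label{reg.1.1}
r\Big(\sum_{i,j} a_{ij}\,e_i\otimes e_j\Big)=\sum_i e_i\otimes \overline{a_{ii}}.
\end{equation}
We write $\der_i\Gamma^2$ and $\der_i\Lambda^2$ for the nonabelian derived functors of $\Gamma^2$ and of the exterior square.

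\begin{prop}
\label{reg.2}
Let $P_\bullet\to M:=M_R$ be a simplicial free resolution,
and let $f$ be the composite $\Gamma^2P_\bullet\subset P_\bullet\otimes_R P_\bullet\to P_\bullet\otimes_R M$.
Then there is a natural equivalence
\[
G(R)\simeq \fib\big(r-f\colon |\Gamma^2P_\bullet|\to |P_\bullet\otimes_R M|\big).
\]
In particular, there is a natural long exact sequence
\begin{equation}
\label{reg.2.1}
\cdots\to \pi_iG(R)\to \der_i\Gamma^2(M)\xrightarrow{r-f}\Tor_i^R(M,M)\to \pi_{i-1}G(R)\to\cdots.
\end{equation}
\end{prop}
\begin{proof}
By (R1),
$\cQ_+^{\geq 1}$ is the fiber of a map $v\colon \cQ_+^{\geq 0}\to \hom_R(-,M)$.
On a finitely generated projective module,
$v$ is the passage from symmetric forms to Tate cohomology,
which sends $b$ to $x\mapsto b(x,x)$.
Apply Theorem \ref{wu.5} and \eqref{wu.2.1} to this Wu datum.
Here $C=M$, and $\boxtimes$ is the derived tensor product over $R$.

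By (R1),
$F(V)$ is an extension of $V\otimes_R\tau_{\geq 0}R^{t\Ztwo}$ by $(V\otimes_RV)_{h\Ztwo}$.
Hence $F$ preserves sifted colimits, and $F(M)\simeq |F(P_\bullet)|$.
By (R2),
we have $F(P)\simeq \Gamma^2P$ for free $P$.
Under this identification, the two maps in \eqref{wu.2.1} are the stated ones.
\end{proof}

\begin{exm}
\label{reg.3}
For $R=\Z$,
the nonzero groups $\der_i\Gamma^2(\Z/2)$ are $\Z/4$ and $\Z/2$ for $i=0,1$,
and the two nonzero $\Tor$ groups are $\Z/2$.
Through \eqref{reg.2.1},
they account for the groups $\Z/2$, $\Z/8$, $\Z/2$ in degrees $-1$, $0$, $1$ of $\Phi^\Ztwo\TCR(\Z;2)$ found in \cite[Theorem C]{DMP}.
\end{exm}

Let $R$ be a noetherian ring that is regular at $2$.
In every local ring of $R$,
the element $2$ is either zero or a nonzerodivisor.
Hence $\Spec R$ is the disjoint union of the supports of the ideal $2R$ and of the annihilator of $2$.
Thus $R$ is the product of a $2$-torsion free ring and a regular $\F_2$-algebra.
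We treat the two cases separately, and we set
\[
d:=
\left\{
\begin{array}{ll}
1&\text{if $R$ is $2$-torsion free},
\\
0&\text{if $R$ is an $\F_2$-algebra}.
\end{array}
\right.
\]
Note that $R[t]$ is again regular at $2$, with the same $d$.
For $d=0$,
the next lemma is one direction of Kunz's theorem \cite{Kunz}.

\begin{lem}
\label{reg.4}
The $R$-module $M:=M_R$ has flat dimension at most $d$.
\end{lem}
\begin{proof}
We first show $\Tor_i^R(k(\fp),M)=0$ for $i>d$ and every prime $\fp$.
If $2\notin \fp$, then $M_\fp=0$.
Otherwise,
let $x_1,\ldots,x_n$ be a regular system of parameters of $R_\fp$,
and resolve $k(\fp)$ by the Koszul complex.
Since $x_j$ acts on $M$ as $x_j^2$ and the sequence $x_1^2,\ldots,x_n^2$ is regular,
we have
\[
\Tor_i^R(k(\fp),M)
\cong
H_i(x_1^2,\ldots,x_n^2;R_\fp/2)
\cong
\Tor_i^{R_\fp}\big(R_\fp/(x_1^2,\ldots,x_n^2),R_\fp/2\big).
\]
In the last two terms, $R_\fp/2$ has its ordinary module structure, which has projective dimension at most $d$.
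This proves the vanishing.

Suppose that the flat dimension exceeds $d$.
Choose a prime $\fp$ maximal among those with $\Tor_i^R(R/\fp,M)\neq 0$ for some $i>d$.
For $x\notin \fp$,
the module $R/(\fp,x)$ has a finite filtration with quotients $R/\mathfrak{q}$ for primes $\mathfrak{q}\supsetneq \fp$.
Hence $\Tor_{i+1}^R(R/(\fp,x),M)=0$,
so $x$ acts injectively on $\Tor_i^R(R/\fp,M)$.
This group therefore embeds in its localization $\Tor_i^R(k(\fp),M)=0$,
a contradiction.
\end{proof}

\begin{prop}
\label{reg.5}
We have $\pi_iG(R)=0$ for $i>d$, and $\pi_iNG(R)=0$ for $i\geq d$.
\end{prop}
\begin{proof}
We claim that $\der_i\Lambda^2(M)=0$ for $i>d$.
If $d=0$, this holds because $M$ is flat.
If $d=1$,
Lemma \ref{reg.4} gives an exact sequence $0\to F_1\to F_0\to M\to 0$ with $F_0$ and $F_1$ flat.
By \cite[\S I.4.3.1]{Ill},
$\der_*\Lambda^2(M)$ is the homology of the Koszul complex
\[
\Gamma^2F_1\to F_1\otimes_R F_0\to \Lambda^2F_0.
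\]
Thus $\der_i\Lambda^2(M)=0$ for $i>2$,
and $\der_2\Lambda^2(M)$ is a submodule of the flat module $\Gamma^2F_1$, hence is $2$-torsion free.
It also vanishes after inverting $2$ since $M[1/2]=0$.
This proves the claim.

For free $P$,
the sequence $0\to \Gamma^2P\to P\otimes_R P\to \Lambda^2P\to 0$ is exact.
Hence the claim implies that
\begin{equation}
\label{reg.5.1}
f\colon \der_i\Gamma^2(M)\to \Tor_i^R(M,M)
\text{ is injective for $i\geq d$}.
\end{equation}
By Lemma \ref{reg.4},
both groups then vanish for $i>d$.
Now \eqref{reg.2.1} shows that $\pi_iG(R)=0$ for $i>d$,
and that $\pi_dG(R)$ is the kernel of $r-f$ on $\der_d\Gamma^2(M)$.

All of this applies to $R':=R[t]$ and $M':=M_{R'}$.
Give $t^k\in R'$ degree $2k$, and give its class $\overline{t^k}\in M'$ degree $k$.
Then $M'$ is a graded $R'$-module.
Choose a simplicial resolution $P_\bullet\to M'$ by nonnegatively graded free $R'$-modules.
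The map $f$ preserves degrees.
For a homogeneous basis element $e$ and $a\in R$,
formula \eqref{reg.1.1} gives
\[
r(at^k\,e\otimes e)=e\otimes \overline{at^k}.
\]
The argument has degree $2(k+\deg e)$, and the value has degree $k+\deg e$.
Since $r$ kills the off-diagonal terms,
it sends degree $2n$ to degree $n$ and kills the odd degrees.
It follows that $r-f$ respects the decomposition into the degree $0$ part and the positive part.
The degree $0$ part of $P_\bullet$ is a free resolution of $M_R$ over $R$,
so the first summand gives $G(R)$.
Writing $(-)_+$ for the positive part, we get
\begin{equation}
\label{reg.5.2}
NG(R)\simeq \fib\big(r-f\colon |\Gamma^2P_\bullet|_+\to |P_\bullet\otimes_{R'}M'|_+\big).
\end{equation}

Let $z\in \der_d\Gamma^2(M')_+$ be nonzero,
and let $z_n$ be its nonzero homogeneous component of the highest degree $n>0$.
The components of $r(z)$ have degrees at most $n/2$.
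Hence the degree $n$ component of $(r-f)(z)$ is $-f(z_n)$,
which is nonzero by \eqref{reg.5.1} for $R'$.
Thus $\pi_dNG(R)=0$.
\end{proof}

Let $\GW_\epsilon^s(R)$ and $\Lth_\epsilon^s(R)$ be the spectra associated with $\cQ_\epsilon^s$.
By (P4),
we have
\[
\Delta^\lambda(R):=\cofib(\GW^\lambda(R)\to \GW_\epsilon^s(R))
\simeq \cofib(\Lth^\lambda(R)\to \Lth_\epsilon^s(R)),
\]
where $\epsilon$ is the sign of $\lambda$.

\begin{thm}
\label{reg.6}
Let $R$ be a noetherian ring that is regular at $2$,
and let $c_\lambda$ be as in \eqref{intro.3.1}.
Then
\[
\pi_n\Delta^\lambda(R)=0\text{ for $n>c_\lambda$},
\quad
\pi_nN\Delta^\lambda(R)=0\text{ for $n\geq c_\lambda$}.
\]
In particular,
$\GW_n^\lambda(R)\to \pi_n\GW_\epsilon^s(R)$ is bijective for $n>c_\lambda$ and injective for $n=c_\lambda$.
\end{thm}
\begin{proof}
By (R3),
we have $\Delta^\qu\simeq \Sigma^2\Delta^\alt\simeq \Sigma^4\Delta^\sym$.
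Hence we may assume $\lambda=\qu$.
By (R1), (P3), and (R3),
the structures $\cQ_+^{\geq m}$ define an exhaustive increasing filtration on $\Delta^\qu$ with successive quotients
\[
\Sigma^2G_-,\quad G_+,\quad \Sigma^{-2}G_-,\quad \Sigma^{-4}G_+,\quad\ldots.
\]

Suppose that $R$ is $2$-torsion free.
Then $\pi_0(-R)^{t\Ztwo}=0$, so $G_-(R)\simeq 0$.
By Proposition \ref{reg.5},
the cofiber of $G(R)\to \Delta^\qu(R)$ is concentrated in degrees $\leq -3$.
Hence
\begin{equation}
\label{reg.6.1}
\pi_n\Delta^\qu(R)\cong \pi_nG(R)\text{ for $n\geq -2$}.
\end{equation}
Suppose that $R$ is an $\F_2$-algebra.
Then $G_-(R)=G(R)$.
By Proposition \ref{reg.5},
the cofiber of $\Sigma^2G(R)\to \Delta^\qu(R)$ is concentrated in degrees $\leq 0$.
Hence
\begin{equation}
\label{reg.6.2}
\pi_n\Delta^\qu(R)\cong \pi_{n-2}G(R)\text{ for $n\geq 1$}.
\end{equation}
These isomorphisms are compatible with $R\to R[t]$.
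In both cases, the theorem now follows from Proposition \ref{reg.5}.
\end{proof}

\section{Homotopy invariance and localization}
\label{inv}

We need the following results of Calm\`es, Harpaz, and Nardin for a finite dimensional regular noetherian scheme $X$.

\begin{itemize}
\item[(S1)] \cite[Theorem 6.3.1]{CHN}.
The functor $\GW_\epsilon^s$ is an $\A^1$-invariant Nisnevich sheaf on smooth $X$-schemes.
It is represented by a motivic spectrum $\KQ$ for $\epsilon=+$ and by $\Sigma_{\P^1}^2\KQ$ for $\epsilon=-$.
\item[(S2)] \cite[\S 5]{CHN}.
For a closed immersion $i\colon Z\to X$ with $Z$ regular,
the fiber of $\GW_\epsilon^s(X)\to \GW_\epsilon^s(X-Z)$ is the spectrum $\GW^s(Z;i^!(\epsilon\cO_X))$ of homotopy symmetric forms on $Z$ with values in $i^!(\epsilon\cO_X)$.
\end{itemize}
By (S1), (P4), and Quillen's theorem,
we also have $N\Lth_\epsilon^s(R)\simeq 0$ for every finite dimensional regular noetherian ring $R$.

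\begin{thm}
\label{inv.1}
Let $R$ be a finite dimensional regular noetherian domain.
Then
\[
\GW_n^\lambda(R)\to \GW_n^\lambda(R[t])
\]
is an isomorphism for $n\geq c_\lambda-1$.
This covers all $\lambda$ and all $n\geq 0$, except for $\lambda=\qu$ and $n=0$ in characteristic $2$.
In that case, the map is not surjective.
\end{thm}
\begin{proof}
By (S1),
we have $N\GW^\lambda(R)\simeq \Sigma^{-1}N\Delta^\lambda(R)$.
Theorem \ref{reg.6} gives the first claim.

Suppose that $R$ has characteristic $2$, and let $K$ be its fraction field.
The Arf invariant is a homomorphism from $\GW_0^\qu(R[t])$ to $K[t]/\{p^2+p\}$.
It sends the form $x^2+xy+ty^2$ to $t$.
This is not the class of a constant, since a nonconstant polynomial $p^2+p$ has even degree.
\end{proof}

\begin{cor}
\label{inv.2}
Let $R$ be a finite dimensional regular noetherian ring,
and set $S:=R[t_1,\ldots,t_k]$.
\begin{enumerate}
\item[\textup{(1)}]
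The maps $\mathrm{Sp}_\infty(R)\to \mathrm{Sp}_\infty(S)$ and $\mathrm{O}_{\infty,\infty}(R)\to \mathrm{O}_{\infty,\infty}(S)$ induce isomorphisms on integral group homology.
\item[\textup{(2)}]
Every nonsingular alternating form over $S$ becomes extended from $R$ after adding hyperbolic planes.
If $R$ is $2$-torsion free,
then the same holds for nonsingular quadratic forms.
\end{enumerate}
\end{cor}
\begin{proof}
A nonsingular alternating or quadratic form $U$ is an orthogonal summand of a sum of hyperbolic planes,
since $U\perp -U$ is hyperbolic.
By the group completion theorem,
the groups in (1) therefore have the homology of the identity components of $\Omega^\infty\GW^\alt$ and $\Omega^\infty\GW^\qu$.
Hence (1) follows from Theorem \ref{inv.1} for $n\geq 1$.

For (2),
let $V$ be a form over $S$, and let $V_0$ be the extension to $S$ of its restriction to the origin.
By Theorem \ref{inv.1} for $n=0$,
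we have $V\perp U\cong V_0\perp U$ for some $U$.
Enlarge $U$ to a sum of hyperbolic planes.
\end{proof}

By (P4) and (R2),
$\Lth_0^\lambda(R)$ is the quotient of $\GW_0^\lambda(R)$ by the hyperbolic forms,
which is the Witt group of forms of type $\lambda$.

\begin{thm}
\label{inv.3}
Let $R$ be a finite dimensional noetherian ring that is regular at $2$.
Then $\Lth_n^\lambda(R)\to \Lth_n^\lambda(R[t])$ is an isomorphism for $n\geq c_\lambda-1$.
\end{thm}
\begin{proof}
By Theorem \ref{reg.6},
it suffices to show $N\Lth_\epsilon^s(R)\simeq 0$.
By (R3), we may take $\epsilon=+$ and omit it.
Let $\bK$ be nonconnective $K$-theory, and let $\bL^s$ be Karoubi $L$-theory.
Both are Zariski sheaves,
and the cofiber of $\Lth^s\to \bL^s$ is the cofiber of $\Kth^{t\Ztwo}\to \bK^{t\Ztwo}$,
see \cite{CHN}.
Since $R$ is noetherian of finite dimension,
a Zariski sheaf of spectra on $\Spec R$ vanishes if its stalks do.

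Each local ring of $R$ is regular or contains $1/2$.
In the first case $N\bK$ vanishes on it,
and in the second case $2$ is invertible on $N\bK$ by Weibel \cite{Weib}.
Hence $2$ is invertible on $N\bK(U)$, and so on its connective cover $N\Kth(U)$, for every affine open $U\subset\Spec R$.
Their Tate constructions vanish, so $N\Lth^s(U)\simeq N\bL^s(U)$.
By (P3),
the stalks of the sheaf $N\bL^s$ are then the spectra $N\Lth^s(R_\fp)$.
These vanish for regular $R_\fp$ as noted above.
They vanish for $2\notin \fp$ by the homotopy invariance of the $L$-theory of $\Z[1/2]$-algebras \cite[\S 2]{KSW}.
\end{proof}

\begin{exm}
\label{inv.4}
The hypothesis at $2$ cannot be dropped.
Over $(\Z/4)[t]$,
the square of every unit is $1$.
Taking determinants up to sign,
we see that the Witt class of $\langle 1+2t\rangle$ does not come from $\Z/4$.
\end{exm}

Let $\Lth^q(R)$ be the $L$-spectrum of $\cQ_+^q$,
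whose homotopy groups are Wall's $4$-periodic groups.
Connolly and Ranicki \cite{CR} identified $N\Lth_n^q(R)$ with Cappell's group $\UNil_n(R;R,R)$.
The decorations on the $L$-groups play no role for regular $R$, since $N\bK(R)\simeq 0$.

\begin{thm}
\label{inv.5}
Let $R$ be a finite dimensional regular noetherian ring.
Set $M':=M_{R[t]}$ with the grading in the proof of Proposition \textup{\ref{reg.5}},
and form all tensor products and derived functors over $R[t]$.
\begin{enumerate}
\item[\textup{(1)}]
If $R$ is $2$-torsion free,
then $N\Lth_0^q(R)=N\Lth_1^q(R)=0$,
and there is an exact sequence
\begin{multline*}
0\to \der_1\Gamma^2(M')_+\xrightarrow{r-f}\Tor_1(M',M')_+\to N\Lth_3^q(R)
\\
\to \der_0\Gamma^2(M')_+\xrightarrow{r-f}(M'\otimes M')_+\to N\Lth_2^q(R)\to 0.
\end{multline*}
\item[\textup{(2)}]
If $R$ is an $\F_2$-algebra,
then $N\Lth_n^q(R)=0$ for odd $n$.
For even $n$, there is an exact sequence
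\[
0\to \Gamma^2(M')_+\xrightarrow{r-f}(M'\otimes M')_+\to N\Lth_n^q(R)\to 0.
\]
\end{enumerate}
\end{thm}
\begin{proof}
The map $\Lth_n^q\to \Lth_n^\qu$ is an isomorphism for $n\leq 1$ over every ring by \cite[\S 1.2]{CDH3}.
Since $N\Lth_+^s(R)\simeq 0$,
we get $N\Lth_n^q(R)\cong \pi_{n+1}N\Delta^\qu(R)$ for $n\leq 1$.
In case (1),
this is $\pi_{n+1}NG(R)$ for $-2\leq n\leq 1$ by \eqref{reg.6.1},
and these four degrees form a period.
In case (2),
this is $\pi_{n-1}NG(R)$ for $n=0,1$ by \eqref{reg.6.2},
and $\Lth^q$ is $2$-periodic since $-1=1$.
Now apply Proposition \ref{reg.5} and the long exact sequence of \eqref{reg.5.2}.
\end{proof}

Finally,
we turn to schemes.
For a separated scheme $X$,
let $\GW^\lambda(X)$ be the limit of $\GW^\lambda(U)$ over the affine open subschemes $U\subset X$.
We refer to \cite{HL} for the classical Grothendieck-Witt theory of schemes and its descent properties.
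Part (2) below is a counterpart in hermitian $K$-theory of the localization sequences for $\THR$ and $\TCR$ in \cite[Theorem 1.1]{Park}.

\begin{thm}
\label{inv.6}
Let $X$ be a connected separated regular noetherian scheme of finite dimension,
and let $c_\lambda$ be the number attached to its function field by \eqref{intro.3.1}.
\begin{enumerate}
\item[\textup{(1)}]
The map $\GW^\lambda(X)\to \GW_\epsilon^s(X)$ is an isomorphism on $\pi_n$ for $n>c_\lambda$.
In this range,
$\GW^\sym$ and $\GW^\qu$ are thus represented in $\SH(X)$ by $\KQ$,
and $\GW^\alt$ is represented by $\Sigma_{\P^1}^2\KQ$.
\item[\textup{(2)}]
For a closed immersion $i\colon Z\to X$ with $Z$ regular,
there is a natural map
\[
\fib\big(\GW^\lambda(X)\to \GW^\lambda(X-Z)\big)\to \GW^s(Z;i^!(\epsilon\cO_X))
\]
that is an isomorphism on $\pi_n$ for $n>c_\lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
By (S1),
$\GW_\epsilon^s(X)$ is also the limit of its values on the affine open subschemes.
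Spectra concentrated in degrees $\leq c_\lambda$ are closed under limits.
Hence Theorem \ref{reg.6} shows that the cofiber $\Delta^\lambda(X)$ of the map in (1) is concentrated in these degrees,
and the same holds for $X-Z$.
This proves (1).
By (S2),
passing to fibers gives the map in (2).
Its cofiber $\fib(\Delta^\lambda(X)\to \Delta^\lambda(X-Z))$ is again concentrated in degrees $\leq c_\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR}
M.~Banagl and A.~Ranicki, \emph{Generalized Arf invariants in algebraic $L$-theory}, Adv. Math., 199 (2006).

\bibitem{CDH1}
B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, and W.~Steimle, \emph{Hermitian $K$-theory for stable $\infty$-categories I: Foundations}, Selecta Math., 29 (2023).

\bibitem{CDH2}
\bysame, \emph{Hermitian $K$-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

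\bibitem{CDH3}
\bysame, \emph{Hermitian $K$-theory for stable $\infty$-categories III: Grothendieck-Witt groups of rings}, arXiv:2009.07225.

\bibitem{CHN}
B.~Calm\`es, Y.~Harpaz, and D.~Nardin, \emph{A motivic spectrum representing hermitian $K$-theory}, arXiv:2402.15136.

\bibitem{Ces}
K.~\v{C}esnavi\v{c}ius, \emph{Problems about torsors over regular rings}, Acta Math. Vietnam., 47 (2022).

\bibitem{CD}
F.~Connolly and J.~F. Davis, \emph{The surgery obstruction groups of the infinite dihedral group}, Geom. Topol., 8 (2004).

\bibitem{CR}
F.~Connolly and A.~Ranicki, \emph{On the calculation of $\mathrm{UNil}$}, Adv. Math., 195 (2005).

\bibitem{DMP}
E.~Dotto, K.~Moi, and I.~Patchkoria, \emph{On the geometric fixed-points of real topological cyclic homology}, arXiv:2106.04891.

\bibitem{DMPR}
E.~Dotto, K.~Moi, I.~Patchkoria, and S.~P. Reeh, \emph{Real topological Hochschild homology}, J. Eur. Math. Soc., 23 (2021).

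\bibitem{Feld}
N.~Feld, \emph{Finite-coefficient Gersten injectivity fails in ramified mixed characteristic}, arXiv:2608.05005.

\bibitem{HS}
F.~Hebestreit and W.~Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.

\bibitem{HL}
M.~Hoyois and M.~Land, \emph{Grothendieck-Witt theory of derived schemes}, arXiv:2508.08905.

\bibitem{Ill}
L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math., 239, Springer, 1971.

\bibitem{Kar}
M.~Karoubi, \emph{Localisation de formes quadratiques I, II}, Ann. Sci. \'Ecole Norm. Sup., 7 (1974) and 8 (1975).

\bibitem{KSW}
M.~Karoubi, M.~Schlichting, and C.~Weibel, \emph{Grothendieck-Witt groups of some singular schemes}, arXiv:2004.07779.

\bibitem{Kunz}
E.~Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math., 91 (1969).

\bibitem{Park}
D.~Park, \emph{Motivic real topological Hochschild spectrum}, arXiv preprint, 2023.

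\bibitem{Park2}
\bysame, \emph{Syntomic cohomology and real topological cyclic homology}, arXiv:2311.06593.

\bibitem{Qui}
D.~Quillen, \emph{Higher algebraic $K$-theory I}, in Lecture Notes in Math., 341, Springer, 1973.

\bibitem{Sch}
M.~Schlichting, \emph{Symmetric versus genuine symmetric forms in Hermitian $K$-theory}, preprint, 2025.

\bibitem{Weib}
C.~Weibel, \emph{Mayer-Vietoris sequences and module structures on $NK_*$}, in Lecture Notes in Math., 854, Springer, 1981.

\bibitem{Wei}
M.~Weiss, \emph{Surgery and the generalized Kervaire invariant I, II}, Proc. London Math. Soc., 51 (1985).

\end{thebibliography}
\end{document}
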